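\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Dr}{\mathcal D}
\newcommand{\mm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Levinson's law for three-dimensional cavities without axial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the size at infinity of steady cavities in three-dimensional potential flow. We assume that the flow is uniform at infinity and that the speed on the obstacle does not exceed the speed on the free surface. No symmetry or convexity is assumed. We prove that the drag $\Dr$ is positive and that the cross-section of the cavity at distance $t$ has area asymptotic, in the mean, to $\sqrt{8\pi\Dr}\;t/\sqrt{\log t}$.

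For convex cavities we obtain Levinson's complete formula of 1946,
\[
g(t)=\Big(\frac{8\Dr}{\pi}\Big)^{1/4}\frac{t^{1/2}}{(\log t)^{1/4}}
\Big[1-\frac{\log\log t}{8\log t}+O\Big(\frac1{\log t}\Big)\Big],
\]
for the mean radius $g$. This covers every axially symmetric flow in our class. For such flows Li, Lin, Weiss and Xie recently proved $g(t)=t^{1/2}(\log t)^{-1/4+o(1)}$ when the obstacle has a concave profile.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Conservation laws and the shape at infinity}

The behavior of a free surface at infinity is often found from a monotonicity formula. No suitable formula is known for three-dimensional cavity flows. Li, Lin, Weiss and Xie \cite{LLWX} overcame this in the axially symmetric case by reducing a Green representation formula to an ordinary differential equation. Their estimates use that the surface is described by a concave function of one variable.

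Here we use the conservation of mass and momentum instead, and we do not parametrize the surface. The central observation is that the flux of axial momentum is tangent to the free surface and crosses the level sets of the disturbance potential in one direction only. This gives an $L^4$ bound for the disturbance velocity that holds up to the free surface, whatever its geometry.

\subsection{Cavity flows}

Write $X=(t,y)\in\R\times\R^2$ and $e=(1,0,0)$. The fluid fills a domain $D\subset\R^3$, and $K:=\R^3\setminus D$ is the union of the obstacle and the cavity. The boundary $\partial D$ consists of a compact, piecewise $C^1$ fixed part $N$ and a $C^1$ free surface $\Gamma$. The domain lies on one side of its boundary, with outer normal $\nu$. The velocity potential $\phi\in C^1(\overline D)$ solves
\begin{equation}\label{eq:pde}
\Delta\phi=0\ \text{ in }D,\qquad
\partial_\nu\phi=0\ \text{ on }N\cup\Gamma,\qquad
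|\nabla\phi|=1\ \text{ on }\Gamma .
\end{equation}
The drag on the obstacle is
\[
\Dr:=\frac12\int_N(1-|\nabla\phi|^2)\,\nu\cdot e\dd\mathcal H^2 .
\]
We refer to \cite{BZ,Gi} for the classical theory.

Suppose that the flow is axially symmetric and that $\Gamma=\{|y|=g(t)\}$. Levinson \cite{Le} assumed that $g$ is a power times a slowly varying function, with a quantitative bound on the variation, and derived
\begin{equation}\label{eq:Lev}
g(t)=\frac{C_*\,t^{1/2}}{(\log t)^{1/4}}
\Big[1-\frac{\log\log t}{8\log t}+O\Big(\frac1{\log t}\Big)\Big].
\end{equation}
Gurevich \cite{Gu} found the leading term independently. The relation $\Dr=\pi C_*^4/8$ also goes back to these works. Scheid \cite{Sc} computed further terms under stronger assumptions. Axially symmetric infinite cavities were constructed by Garabedian, Lewy and Schiffer \cite{GLS}, and Caffarelli and Friedman \cite{CF} proved that they grow sublinearly.

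The first result without an ansatz is \cite[Theorem 1]{LLWX}. For axially symmetric flows that satisfy (H2) and (H3) below and grow sublinearly, it gives
\[
g(t)\le C_\varepsilon t^{1/2}(\log t)^{-1/4+\varepsilon}\qquad\text{for every }\varepsilon>0 .
\]
If the profile of $N$ is concave, it also gives the lower bound with exponent $-1/4-\varepsilon$. Its authors expect an extension to convex cavities without symmetry. Since then, Zhang \cite{Zh} has obtained growth with exponent $1/2+o(1)$ for planar compressible flows with vorticity, and Cheng, Liu and Pei \cite{CLP} have constructed axially symmetric cavities with swirl in a nozzle. Non-symmetric cavities have been studied by formal slender-body and perturbation methods; see \cite{Lo,Zhu}. We know of no rigorous result on their growth.

\subsection{Main results}

Our assumptions are the following.
\begin{enumerate}[label=(H\arabic*)]
\item $K$ is an unbounded subset of $\{t\ge1\}$, and $K\cap\{t\le T\}$ is bounded for every $T$.
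\item $|\nabla\phi|\le1$ on $N$.
\item $\nabla\phi(X)\to e$ as $|X|\to\infty$ in $D$.
\end{enumerate}
Condition (H1) says that the cavity is semi-infinite. Condition (H2) is Brillouin's requirement that the pressure on the obstacle be at least the cavity pressure. Let $K_t:=\{y:(t,y)\in K\}$, and let $|K_t|$ be its area.

\begin{theorem}\label{thm:general}
Let $\phi$ solve \eqref{eq:pde} and assume \textup{(H1)--(H3)}. Then $\Dr>0$. With $\mathcal S(t):=\sqrt{8\pi\Dr}\;t/\sqrt{\log t}$ we have
\[
\limsup_{t\to\infty}\frac{|K_t|}{\mathcal S(t)}=1
\qquad\text{and}\qquad
\lim_{T\to\infty}\frac1T\int_T^{2T}\Big|\frac{|K_t|}{\mathcal S(t)}-1\Big|\dd t=0 .
\]
In particular, the volume of $K\cap\{t\le T\}$ is $(1+o(1))\sqrt{2\pi\Dr}\;T^2/\sqrt{\log T}$. Moreover, $|y|\le Ct^{1/2}(\log t)^{1/4}$ on $K_t$ for large $t$.
\end{theorem}

\begin{theorem}\label{thm:convex}
Assume in addition that $K\cap\{t\ge t_0\}$ is convex for some $t_0$, and put $g(t):=\sqrt{|K_t|/\pi}$.
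\begin{enumerate}[label=\textup{(\roman*)}]
\item Formula \eqref{eq:Lev} holds with $C_*=(8\Dr/\pi)^{1/4}$.
\item There are $c,C>0$ such that, for large $t$, the section $K_t$ contains a disc of radius $cg(t)$ and lies in $\{|y|\le Cg(t)\}$.
\item If $K_t/g(t)$ converges in the Hausdorff metric, then its limit is the closed unit disc.
\end{enumerate}
\end{theorem}

In the axially symmetric setting of \cite{LLWX}, conditions (H2) and (H3) imply that $g$ is concave along $\Gamma$ \cite[Lemma 2.2]{LLWX}. The convexity assumption then holds automatically, and we obtain the following.

\begin{corollary}\label{cor:axi}
Every axially symmetric cavity flow in the setting of \cite{LLWX} that satisfies \textup{(H2)} and \textup{(H3)} obeys \eqref{eq:Lev} with $C_*=(8\Dr/\pi)^{1/4}>0$, whatever the profile of $N$.
\end{corollary}

\begin{remark}
The cavities of \cite{GLS,CF} behind a cone satisfy \textup{(H2)} and \textup{(H3)}; see \cite[Remark 1.1]{LLWX}. Hence flows with the expansion \eqref{eq:Lev} exist. We do not address existence without symmetry.
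\end{remark}

\begin{remark}
Two questions remain open. We do not prove that the rescaled sections converge; Theorem \ref{thm:convex} only excludes limits other than the disc. Also, without convexity, our lower bound for $|K_t|$ holds in the mean and not for every $t$.
\end{remark}

\subsection{Key ideas and structure of the paper}

Let $V=\phi-t$. Slender-body theory suggests that $V\approx m(t)\log|y|+\mathrm{const}(t)$ outside a tube of radius $L$ around the cavity. The balances of mass and momentum then read
\[
\frac{\mathrm d}{\mathrm dt}|K_t|\approx2\pi m,\qquad
\Dr\approx\pi m^2\log\frac tL+\frac12\int_{|y|<L}|\nabla V|^2\dd y .
\]
Levinson's law follows if $L=t^{1/2+o(1)}$ and the last integral is negligible. The difficulty is that a general cavity may contain folds and jets that carry energy.

In Section \ref{sec:pre} we show that $V$ and $-\partial_tV$ are positive harmonic functions, and we bound the width of the cavity. Section \ref{sec:identity} proves the momentum balance on dyadic scales. Section \ref{sec:initial} derives an initial growth estimate, the positivity of the drag and the $L^4$ bound. In Section \ref{sec:near} we show that the energy in the tube tends to zero on most scales. A Tauberian step in Section \ref{sec:area} gives Theorem \ref{thm:general}, and Section \ref{sec:convex} treats convex cavities.

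The overall plan of an initial bound, a refinement and a Tauberian step follows \cite{LLWX}. So do the maximum principle for the speed and the comparison of arc and chord in Lemma \ref{lem:geom}.

\subsection{Notations}

We set $\rho=|y|$ and
\[
u=\nabla\phi,\qquad v=\nabla V=(-w,v'),\qquad
p=\tfrac12(1-|u|^2)=w-\tfrac12|v|^2 .
\]
Thus $u_1=1-w$ and $\partial_tV=-w$. The radial component of $v'$ is $v_\rho$. The disc $\{|y|<r\}$ is $B_r$, the section of $D$ is $D_t$, and $\bar h(t,\rho)$ is the mean of $h(t,\cdot)$ over $\partial B_\rho$. We let $d(T)$ be the least number $\ge1$ such that $\rho\le d(T)$ on $K\cap\{t\le T\}$.

We write $a\lesssim b$ for $a\le Cb$. Constants may depend on the flow but not on the scale, and all scales are taken sufficiently large. Conditions (H1)--(H3) are assumed throughout.

\section{Preliminaries}\label{sec:pre}

\subsection{Geometric properties of the free boundary}

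\begin{lemma}\label{lem:geom}
We have $p\ge0$, $|v|^2\le2w$ and $w>0$ in $D$. Moreover, $d(T)=o(T)$. If $X$ lies downstream of $Z$ on a streamline in $\Gamma$, then
\begin{equation}\label{eq:chord}
V(X)-V(Z)\ge|X-Z|-(X-Z)\cdot e\ge0 .
\end{equation}
After adding a constant to $\phi$, we have $V\ge|X|-t$ on $\partial D$ and $V>0$ in $D$.
\end{lemma}

\begin{proof}
The function $|u|^2$ is subharmonic, at most $1$ on $\partial D$, and tends to $1$ at infinity. Hence $p\ge0$, which is the inequality $|v|^2\le2w$. If the harmonic function $w$ vanished in $D$, then $v\equiv0$ and $\nu\cdot e=0$ on $\partial D$. The divergence theorem would give $|K_t|=0$ for all $t$, which is impossible.

Choose a closed ball $\mathcal B\supset N$ outside which $u_1\ge1/2$. The field $u$ is a continuous unit tangent field on $\Gamma$, so it has integral curves there. Along them $\phi$ increases by arc length, which gives \eqref{eq:chord}. Since $t\ge1$ on $\Gamma$, a backward streamline from any point of $\Gamma\setminus\mathcal B$ reaches $\mathcal B$. The slopes of the streamlines tend to zero by (H3), so $d(T)=o(T)$. By \eqref{eq:chord}, $\phi-|X|$ is bounded below on $\partial D$. We normalize so that $\phi\ge|X|$ there.

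Let $X\in D$. Choose $Z_k\in K$ with $|Z_k|\to\infty$, so that $a_k:=(Z_k-X)/|Z_k-X|\to e$. Let $Z$ be the first point of $\partial D$ on the segment from $X$ to $Z_k$. Since $|u|\le1$,
\[
\phi(X)\ge|Z|-|Z-X|\ge a_k\cdot Z-a_k\cdot(Z-X)=a_k\cdot X .
\]
Thus $V\ge0$, and $V>0$ by the strong maximum principle.
\end{proof}

\subsection{The blow-down of the disturbance potential}

The function $M(R):=V(-Re)$ is positive and increasing. Let $P:=\{se:s\ge0\}$.

\begin{lemma}\label{lem:blow}
As $R\to\infty$, $V(RX)/M(R)\to1$ locally uniformly in $\R^3\setminus P$. In particular, $M(2R)/M(R)\to1$. Moreover,
\begin{gather}
0<V(t,y)\le V(0,y)\lesssim M(\rho)\qquad\text{if }t\ge0,\ \rho>d(t),\label{eq:shadow}\\
d(T)^2\lesssim TM(T).\label{eq:width}
\end{gather}
\end{lemma}

\begin{proof}
Since $d(T)=o(T)$, Harnack's inequality gives subsequential limits $U$ that are positive and harmonic in $\R^3\setminus P$. They satisfy $U(-e)=1$ and $\partial_tU\le0$. The half-line $P$ is polar, so $U$ extends to a positive superharmonic function on $\R^3$. By the Riesz decomposition,
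\[
U=c+\int_0^\infty|X-se|^{-1}\dd\lambda(s)
\]
with a measure $\lambda\ge0$; see \cite[Chapters 4 and 5]{AG} for both facts. If $\lambda\ne0$, then $\partial_tU(-e)>0$. Hence $U\equiv1$.

Since $w>0$, we obtain \eqref{eq:shadow}. Now let $y$ maximize $\rho$ on $K\cap\{t\le T\}$, and let $t\le T$ be the least value with $(t,y)\in K$. Then
\[
\frac{\rho^2}{3T}\le\sqrt{t^2+\rho^2}-t\le V(t,y)\le V(0,y)\lesssim M(T).\qedhere
\]
\end{proof}

It follows that $M(T)=T^{o(1)}$ and $4d(16T)\le T^{0.55}$ for large $T$.

\subsection{An auxiliary inequality}

\begin{lemma}\label{lem:conc}
Let $1\le L\le T^{0.55}$, and let $h>0$ be harmonic near $\{T/4\le t\le8T,\ L\le\rho\le4T\}$. Then
\[
\int_{T/2}^{4T}\bar h(t,\rho)\dd t\lesssim\int_{T/4}^{8T}\bar h(t,r)\dd t
\qquad\text{for }L\le\rho\le4T,\quad T^{0.6}\le r\le T^{0.9}.
\]
\end{lemma}

\begin{proof}
Put $\kappa=\pi/(8T-T/4)$ and $f(\rho)=\int_{T/4}^{8T}\sin(\kappa(t-T/4))\,\bar h(t,\rho)\dd t$. Two integrations by parts and $h>0$ give $f''+f'/\rho\le\kappa^2f$. The Bessel function $z=I_0(\kappa\rho)$ solves the corresponding equation, and $1\le z\le C$ on $[L,4T]$. Therefore $(\rho z^2(f/z)')'\le0$. That is, $f/z$ is a positive concave function of $s=\int\mathrm d\rho/(\rho z^2)$.

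The $s$-interval has length $\lesssim\log T$, and the point corresponding to $r$ has distance $\gtrsim\log T$ from both ends. Hence $\sup f\lesssim f(r)$.
\end{proof}

Take $h=V$, $\rho=T$ and $r=T^{0.6}$. By Lemma \ref{lem:blow} we get $M(T)\lesssim M(T^{0.6})$, and so
\begin{equation}\label{eq:doubling}
M(R^2)\lesssim M(R).
\end{equation}

\section{A momentum identity for the cavity problem}\label{sec:identity}

\subsection{Conservation laws}

Define the flux
\[
J:=wu-pe=wv+\tfrac12|v|^2e .
\]
Direct computation gives
\begin{equation}\label{eq:alg}
\begin{gathered}
|J|=\tfrac12|v|^2,\qquad J_1=\tfrac12|v|^2-w^2,\qquad J\cdot v=\tfrac12w|v|^2,\\
u\cdot v=\tfrac12|v|^2-p,\qquad |v'|^2+2p=2w-w^2 .
\end{gathered}
\end{equation}
The fields $u$, $J$ and $u\otimes u+pI$ are divergence free in $D$. Also $u\cdot\nu=0$ on $\partial D$ and $p=0$ on $\Gamma$. Let $\zeta$ and $\xi$ be Lipschitz with bounded support, where $\zeta$ is scalar and $\xi$ is $\R^2$-valued and vanishes on $N$. Then
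\begin{gather}
\int_Du\cdot\nabla\zeta=0,\label{eq:mass}\\
\int_DJ\cdot\nabla\zeta=-\int_N\zeta\,p\,\nu\cdot e\dd\mathcal H^2,\label{eq:axial}\\
\int_D\big(v'\cdot(u\cdot\nabla)\xi+p\operatorname{div}_y\xi\big)=0.\label{eq:trans}
\end{gather}
For $\rho>d(t)$ we put
\[
\Psi(t,\rho):=\pi\rho^2-\int_{D_t\cap B_\rho}u_1\dd y=|K_t|+\int_{D_t\cap B_\rho}w\dd y .
\]
By conservation of mass,
\begin{equation}\label{eq:Psi}
\partial_t\Psi=2\pi\rho\,\partial_\rho\bar V,\qquad \partial_\rho\Psi=2\pi\rho\,\bar w\ge0 .
\end{equation}

\subsection{Estimates on a dyadic scale}

Whenever an index $j\ge j_0$ is in use, we write $T=2^j$. Here $j_0$ is large and fixed. Define
\[
L_j:=4d(16T),\qquad
\omega_j^0:=\sup_{L_j\le\rho\le4T}\int_{T/2}^{4T}\bar w(t,\rho)\dd t,\qquad
\omega_j:=\sum_{i\ge j_0}\Big(\frac34\Big)^{|i-j|}\omega_i^0 .
\]
By \eqref{eq:shadow}, $\omega_j^0\lesssim M(T)$. Since $M$ varies slowly,
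\begin{equation}\label{eq:omega}
0<\omega_j\lesssim M(T),\qquad \omega_{j\pm1}\le\tfrac43\omega_j .
\end{equation}
On most scales $\omega_j$ is much smaller than $M(T)$.

\begin{lemma}\label{lem:tele}
For $i\le n\le1.2\,i$ and $r=2^{0.8i}$,
\[
\sum_{j=i}^n\omega_j\lesssim\bar V(2^i,r)-\bar V(2^n,r)+\omega_i+\omega_n\lesssim M(2^i).
\]
\end{lemma}

\begin{proof}
The definition of $\omega_j$ gives $\sum_{j=i}^n\omega_j\lesssim\sum_{j=i+2}^{n-3}\omega_j^0+\omega_i+\omega_n$. By Lemma \ref{lem:conc} with $h=w$, each term of the last sum satisfies
\[
\omega_j^0\lesssim\bar V(2^{j-2},r)-\bar V(2^{j+3},r).
\]
These bounds telescope. The second inequality of the lemma follows from \eqref{eq:shadow}, \eqref{eq:doubling} and \eqref{eq:omega}.
\end{proof}

Let $\mathcal O_j:=\{|t|\le4T,\ T\le\rho\le4T\}\cup\{-4T\le t\le-T,\ \rho\le4T\}$.

\begin{lemma}\label{lem:basic}
We have
\begin{align}
\int_{T/2}^{4T}w(t,y)\dd t&\lesssim\omega_j&&\text{for }L_j\le|y|\le4T,\label{eq:line}\\
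|v|&\lesssim\omega_j/T&&\text{in }\mathcal O_j,\label{eq:outer}\\
\int_T^{2T}\!\int_{D_t\cap B_r}w\dd y\dd t&\lesssim r^2\omega_j&&\text{for }L_j\le r\le T/2.\label{eq:tube}
\end{align}
\end{lemma}

\begin{proof}
Harnack's inequality along circles gives \eqref{eq:line}. It also gives $w\lesssim\omega_j^0/T$ near $\mathcal O_j$, so that $|\nabla w|\lesssim\omega_j^0/T^2$ in $\mathcal O_j$. We integrate $\partial_tv=-\nabla w$ from $t=-\infty$ and find $|v|\lesssim\sum_{i\ge j}2^{-i}\omega_i^0\le\omega_j/T$. This is \eqref{eq:outer}. Together with \eqref{eq:Psi}, it yields
\begin{equation}\label{eq:PsiT}
\Psi(t,T)\lesssim T\omega_j\qquad\text{for }|t|\le4T .
\end{equation}

For \eqref{eq:tube}, choose a cutoff $\theta(t)$ that equals $1$ on $[T,2T]$ and is supported in $[T/2,4T]$, with $|\theta'|\lesssim\sqrt\theta/T$ and $|\theta''|\lesssim T^{-2}$. Choose $\beta(\rho)$ that equals $1$ on $[0,r]$ and $0$ beyond $2r$, with $|\beta'|\lesssim1/r$. Then \eqref{eq:trans} with $\xi=\theta\beta y$ gives
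\[
\int_D\theta\beta(2w-w^2)=-\int_D\theta\rho\beta'(v_\rho^2+p)-\int_D\theta'\beta\,y\cdot v'+\int_D\theta'\beta w\,y\cdot v' .
\]
The left side is at least $\int_D\theta\beta w$. The first term on the right is $O(r^2\omega_j)$, by \eqref{eq:line} and $v_\rho^2+p\le2w$.

For the second term put $\gamma(\rho)=\int_\rho^\infty s\beta(s)\dd s\lesssim r^2$. We apply \eqref{eq:mass} with $\zeta=\theta'\gamma$ and use $\int_{\R^3}\theta''\gamma=0$. This gives
\[
-\int_D\theta'\beta\,y\cdot v'=\int_K\theta''\gamma+\int_D\theta''\gamma\,w=O(r^2\omega_j)
\]
by \eqref{eq:PsiT}. The integrand of the third term is at most $\frac12\theta\beta w+Cr^2T^{-2}\beta w\one_{\{T/2<t<4T\}}$. We absorb the first part and apply \eqref{eq:PsiT} to the second.
\end{proof}

\subsection{The perturbed momentum identity}

For $L\ge L_j$ define
\[
E_j(L):=\frac1T\int_T^{2T}\!\int_{D_t\cap B_{2L}}|v|^2\dd y\dd t .
\]

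\begin{proposition}\label{prop:id}
There are numbers $m_j=O(\omega_j)$ and $\delta_j\to0$ with the following properties. For $T/2\le t\le4T$ and $L_j\le\rho\le T$,
\begin{equation}\label{eq:profile}
\bar V(t,\rho)=M(T)-m_j\log\frac T\rho+O(\omega_j).
\end{equation}
For $L_j\le L\le T^{0.6}$,
\begin{equation}\label{eq:drag}
-C\omega_j^2-\delta_j\frac{L^2\omega_j}{T}\le\Dr-\pi m_j^2\log\frac TL\le C\big(\omega_j^2+E_j(L)\big).
\end{equation}
Moreover, there are cutoff functions $0\le\zeta_j\le1$, equal to $1$ on $[-T,T]\times B_T$, such that
\begin{equation}\label{eq:flux}
\int_D|J|\,|\nabla\zeta_j|\lesssim j\omega_j^2+M(T)\omega_j .
\end{equation}
\end{proposition}

\begin{proof}
Fix $\eta=\eta_0^2$ with $\eta_0\in C_c^\infty(1,2)$ and $\int\eta=1$. Write $\langle f\rangle=T^{-1}\int\eta(t/T)f\dd t$.

\textit{Step 1. The mean potential.} Let $b(y)=\langle V\rangle$ on the annulus $\{L_j<\rho<2T\}$. By \eqref{eq:line},
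\begin{equation}\label{eq:Vb}
|V-b|\lesssim\omega_j\quad\text{for }T/2\le t\le4T,\qquad
\Delta_yb=\langle\partial_tw\rangle=O(\omega_j/T^2).
\end{equation}
Let $b_1$ be the logarithmic potential of $\Delta_yb$, extended by zero outside the annulus. Then $|\nabla b_1|\lesssim\omega_j/T$ in $B_{2T}$. We can write
\[
b-b_1=m_j\log\rho+\operatorname{Re}f
\]
with $f$ holomorphic in the annulus; this defines $m_j$. By orthogonality,
\begin{equation}\label{eq:orth}
\int_{r_1<\rho<r_2}|\nabla(b-b_1)|^2=2\pi m_j^2\log\frac{r_2}{r_1}+\int_{r_1<\rho<r_2}|f'|^2 .
\end{equation}
On $\{T<\rho<2T\}$ the left side is $O(\omega_j^2)$ by \eqref{eq:outer}, so $m_j=O(\omega_j)$. The circular means of $\operatorname{Re}f$ are constant, and $\bar b(T)=M(T)+O(\omega_j)$ by \eqref{eq:outer}. This proves \eqref{eq:profile}.

\textit{Step 2. The flux through the shell $\mathcal A=\{2L<\rho<T\}$.} Let $h=V-b$. Then $\langle h\rangle=0$, and $\Delta h$ does not depend on $t$. Let $\beta(\rho)$ be a standard cutoff that equals $1$ on $[2L,T]$ and is supported in $[L,2T]$. Then $\int\eta(t/T)\beta^2h\Delta h=0$. Caccioppoli's argument and \eqref{eq:Vb} give
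\[
\Big\langle\int_{\mathcal A}|\nabla h|^2\Big\rangle
\le\frac4T\int h^2\big|\nabla\big(\eta_0(t/T)\beta\big)\big|^2\lesssim\omega_j^2 .
\]
We have $\partial_th=-w$ and $\langle|v|^2\rangle=|\nabla b|^2+\langle|\nabla h|^2\rangle$. Put $\Phi^2=\int_{\mathcal A}|f'|^2$. Using \eqref{eq:orth} and the bound for $\nabla b_1$, we see that both $\langle\int_{\mathcal A}J_1\rangle$ and $\langle\int_{\mathcal A}|J|\rangle$ equal
\begin{equation}\label{eq:shell}
\pi m_j^2\log\frac TL+\frac12\Phi^2+O(\omega_j^2+\omega_j\Phi).
\end{equation}
Compare the Laurent series of $f$ term by term, and use \eqref{eq:orth} again. This gives
\begin{equation}\label{eq:Phi}
\Phi^2\le\int_{L<\rho<2L}|f'|^2+\int_{T<\rho<2T}|f'|^2\lesssim E_j(L)+\omega_j^2 .
\end{equation}

\textit{Step 3. Conclusion.} Let $\zeta_j=\theta(t)\beta_1(\rho)$. Here $\theta$ is even, $\theta(0)=1$, and $\theta'=-\eta(t/T)/T$ for $t>0$. The function $\beta_1$ is a standard cutoff from $[0,T]$ to $[0,2T]$. By \eqref{eq:axial} and \eqref{eq:outer},
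\[
\Dr=\Big\langle\int_{D_t\cap B_T}J_1\Big\rangle+O(\omega_j^2).
\]
The contribution of $B_{2L}$ lies between $-\langle\int_{D_t\cap B_{2L}}w^2\rangle$ and $CE_j(L)$. By \eqref{eq:tube}, this lower bound is at least $-\delta_jL^2\omega_j/T$, where $\delta_j=C\sup_{t\ge T}w\to0$. Together with \eqref{eq:shell} and \eqref{eq:Phi}, this proves \eqref{eq:drag}.

Finally, $E_j(L_j)\lesssim M(T)\omega_j$ by \eqref{eq:tube} and \eqref{eq:width}. So \eqref{eq:flux} follows from \eqref{eq:outer}, \eqref{eq:shell} and \eqref{eq:Phi} with $L=L_j$.
\end{proof}

\section{An initial growth estimate and the sign of the drag}\label{sec:initial}

\begin{proposition}\label{prop:initial}
With $\Dr_+=\max\{\Dr,0\}$, we have $\limsup_{R\to\infty}M(R)/\sqrt{\log R}\le C\sqrt{\Dr_+}$. Consequently,
\begin{equation}\label{eq:initial}
M(T)\lesssim\sqrt{\log T},\qquad d(T)^2\lesssim T\sqrt{\log T},\qquad |m_j|\lesssim j^{-1/2}.
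\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:tele}, for large $n$ there is $j\in[n,1.1n]$ with $\omega_j\lesssim M(2^n)/n$. By \eqref{eq:width} and \eqref{eq:doubling}, $L_j^2/T\lesssim M(2^n)$. The first inequality in \eqref{eq:drag} with $L=L_j$ therefore gives
\[
nm_j^2\le C\Dr_++o\big(M(2^n)^2/n\big).
\]
We use \eqref{eq:profile} with $\rho=T^{0.6}\le2^{2n/3}$, and then Lemma \ref{lem:blow}:
\begin{align*}
M(2^n)\le M(T)&\le\bar V(0,\rho)+|m_j|\log T+C\omega_j\\
&\le(1+o(1))M(2^{2n/3})+C\sqrt{n\Dr_+}+o(M(2^n)).
\end{align*}
Put $Q(s)=M(2^s)/\sqrt s$. Since $\sqrt{2/3}<0.9$ and $M$ varies slowly, $Q(s)\le0.9\,Q(2s/3)+C\sqrt{\Dr_+}$ for all large real $s$. Iteration proves the first claim. The last two bounds in \eqref{eq:initial} follow from \eqref{eq:width} and from \eqref{eq:profile} with $\rho=L_j$.
\end{proof}

\begin{lemma}\label{lem:unbounded}
$M(R)\to\infty$ as $R\to\infty$.
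\end{lemma}

\begin{proof}
Suppose that $M$ is bounded. Then $d(t)^2\le C_1t$ for large $t$. Put $a=16C_1$ and $\lambda(s)=1/(s\log^2(s/a))$, and define
\[
W(X)=\int_{2a}^\infty\Big(\frac1{|X|}-\frac1{|X-se|}\Big)\lambda(s)\dd s .
\]
This function is harmonic off $P$, and $W\le C/|X|$.

Let $\rho^2=2C_1t$ with $t$ large, and put $\Lambda=\log(t/a)$. The range $s>2t$ contributes at most $1/(t\Lambda)$ to $W$. The integrand is nonpositive for $s\le2t$. Since $\lambda$ is convex, the range $|s-t|\le t/2$ contributes at most $(2-2\log(t/\rho))/(t\Lambda^2)$. Hence
\[
W\le\frac{\Lambda-\log(t^2/\rho^2)+2}{t\Lambda^2}=\frac{2-\log8}{t\Lambda^2}<0 .
\]
For large $R_0$, the closure of $\{\rho^2>2C_1t,\ |X|>R_0\}$ lies in $D$. The maximum principle gives $w\ge cW$ in this set for some $c>0$. Therefore
\[
M'(R)=w(-Re)\ge\frac{c}{2R\log(R/a)}
\]
for large $R$. The right side is not integrable, which is a contradiction.
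\end{proof}

The next proposition contains the $L^4$ bound announced in the introduction.

\begin{proposition}\label{prop:level}
The drag is positive, and for every $s>0$,
\begin{equation}\label{eq:L4}
\int_{D\cap\{V<s\}}|v|^4\le2\int_{D\cap\{V<s\}}w|v|^2\lesssim s .
\end{equation}
\end{proposition}

\begin{proof}
Let $F:[0,\infty)\to[0,1]$ be Lipschitz and nonincreasing. We test \eqref{eq:axial} with $F(V)\zeta_j$ and use $J\cdot v=\frac12w|v|^2$:
\begin{equation}\label{eq:level}
\frac12\int_D|F'(V)|\,w|v|^2\zeta_j=\int_NF(V)\,p\,\nu\cdot e\dd\mathcal H^2+\int_DF(V)\,J\cdot\nabla\zeta_j .
\end{equation}
By Lemma \ref{lem:tele}, there is a sequence $j\to\infty$ with $\omega_j\lesssim M(T)/j$. Along it, the last integral is $O(M(T)^2/j)=O(1)$ by \eqref{eq:flux} and \eqref{eq:initial}. The choice $F(V)=(1-V/s)_+$ gives \eqref{eq:L4}.

Suppose that $\Dr\le0$. Then $M(T)^2/j\to0$ by Proposition \ref{prop:initial}. Choose $F$ equal to $1$ on $[0,\max_NV]$ and strictly decreasing afterwards. The right side of \eqref{eq:level} tends to $\Dr\le0$. The left side is bounded below by a positive constant, by Lemma \ref{lem:unbounded} and $w>0$. This is a contradiction.
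\end{proof}

\section{Refined estimate near the cavity}\label{sec:near}

By \eqref{eq:initial} we can fix $C_2$ such that $\tilde L_j:=C_2T^{1/2}(\log T)^{1/4}\ge L_j$. The estimates so far show that $E_j(\tilde L_j)$ is bounded on average. We now show that its averages tend to zero.

\begin{proposition}\label{prop:near}
$\displaystyle\lim_{n\to\infty}\frac1n\sum_{j=n}^{2n}E_j(\tilde L_j)=0$.
\end{proposition}

\begin{proof}
\textit{Step 1. Set up.} Let $R=2^n$, $x=\log R$ and $A=\sqrt x$. Put $\ell(t)=C_3\sqrt{At}$. We take $C_3$ so large that $\ell(t)\ge2\tilde L_j$ whenever $T\le t\le2T$ and $R^{1/2}<t<R^3$. Define
\[
\Omega=D\cap\{R^{1/2}<t<R^3,\ \rho<\ell(t)\},\qquad
[f]=\frac1x\int_\Omega\frac ft\dd X .
\]
Let $\vartheta$ be the square of a smooth cutoff that equals $1$ on $[1,5/2]$ and is supported in $(1/2,3)$. Then $|\vartheta'|\lesssim\sqrt\vartheta$. We evaluate $\vartheta$ and $\vartheta'$ at $(\log t)/x$. It suffices to prove $[\vartheta|v|^2]\to0$.

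By \eqref{eq:tube}, Lemma \ref{lem:tele} and \eqref{eq:initial}, we have $[w]\lesssim x^{-1}A\sum\omega_j\lesssim1$, where the sum is over the scales that meet $\Omega$. Using also (H3), we obtain
\begin{equation}\label{eq:n1}
[|v|^2]\le2[w]\lesssim1,\qquad [w^2]=o(1),\qquad
[t^{-1}\one_{\{\rho<\varepsilon\ell\}}]\lesssim\varepsilon^2A\quad(0<\varepsilon\le1).
\end{equation}
Fix a large number $\Lambda$. Let $F$ equal $1$ on $[0,\Lambda A]$ and $0$ on $[2\Lambda A,\infty)$, and let it be linear in between. Put $G=1-F$. Both functions are evaluated at $V$. With $\chi=\one_{\{V<2\Lambda A\}}$, estimate \eqref{eq:L4} gives
\begin{equation}\label{eq:n2}
[t|v|^4\chi]\le2[tw|v|^2\chi]\lesssim\Lambda/A .
\end{equation}

\textit{Step 2. The region where $V$ is moderate.} We test \eqref{eq:axial} with $\vartheta F(V)(1-\rho/\ell)_+$ and divide by $x$. Since $\ell'=\ell/(2t)$, the identities \eqref{eq:alg} give
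\[
\Big[\vartheta F\frac{\rho}{2\ell}J_1\Big]
\le\Big[\frac t\ell\,w|v|\chi\Big]+\frac1{\Lambda A}[tw|v|^2\chi]+\frac Cx[|v|^2].
\]
By the Cauchy--Schwarz inequality, the first term on the right is at most
\[
CA^{-1/2}[tw|v|^2\chi]^{1/2}[w]^{1/2}\lesssim\sqrt\Lambda/A .
\]
The other two terms are $O(1/x)$. Since $J_1=\frac12|v|^2-w^2$, it follows that $[\vartheta F|v|^2\rho/\ell]\to0$. Near the axis we use \eqref{eq:n1} and \eqref{eq:n2}:
\[
[F|v|^2\one_{\{\rho<\varepsilon\ell\}}]\le[t|v|^4\chi]^{1/2}[t^{-1}\one_{\{\rho<\varepsilon\ell\}}]^{1/2}\lesssim\varepsilon\sqrt\Lambda .
\]
Letting $n\to\infty$ and then $\varepsilon\to0$, we conclude that
\begin{equation}\label{eq:low}
[\vartheta F|v|^2]\to0\qquad\text{for each fixed }\Lambda .
\end{equation}

\textit{Step 3. The region where $V$ is large has small area.} By \eqref{eq:shadow}, $V\lesssim A$ on $\Omega\cap\{\rho\ge\ell/2\}$. So $G$ vanishes there if $\Lambda$ is large, and we may extend $\vartheta G$ by zero outside $\Omega$. Test \eqref{eq:mass} with $\vartheta G/t$. We have $u\cdot v\le\frac12|v|^2$ and $0\le G'\le1/(\Lambda A)$. Hence
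\[
\Big[\frac{\vartheta Gu_1}t\Big]\le\frac{[|v|^2]}{2\Lambda A}+\Big[\frac{|\vartheta'|}x\frac{Gu_1}t\Big].
\]
Now use $|\vartheta'|/x\le\frac12\vartheta+Cx^{-2}$, $\frac12\le u_1\le1$ and \eqref{eq:n1}. For large $n$ we get
\begin{equation}\label{eq:smallarea}
[\vartheta G/t]\lesssim\frac1{\Lambda A}+\frac A{x^2}\lesssim\frac1{\Lambda A}.
\end{equation}

\textit{Step 4. This region has small energy.} Take $\xi=\vartheta Gy/t$ in \eqref{eq:trans}. By \eqref{eq:alg},
\[
[\vartheta G(2w-w^2)]=-\frac12\big[\vartheta G'|v|^2\,y\cdot v'\big]
+\Big[\Big(\vartheta-\frac{\vartheta'}x\Big)\frac{Gu_1}t\,y\cdot v'\Big].
\]
We insert $|y|\lesssim\sqrt{At}$ and use the Cauchy--Schwarz inequality with \eqref{eq:n1}, \eqref{eq:n2} and \eqref{eq:smallarea}:
\[
[\vartheta G|v|^2]\le2[\vartheta Gw]
\lesssim\frac{\sqrt A}{\Lambda A}[t|v|^4\chi]^{1/2}+\sqrt A\,[\vartheta G/t]^{1/2}\lesssim\Lambda^{-1/2}.
\]
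The constants do not depend on $\Lambda$. Together with \eqref{eq:low}, this gives $\limsup[\vartheta|v|^2]\lesssim\Lambda^{-1/2}$. Now let $\Lambda\to\infty$.
\end{proof}

\section{A Tauberian step and the area law}\label{sec:area}

Put $\mm=\sqrt{2\Dr/\pi}$, so that $\mathcal S(t)=2\pi\mm t/\sqrt{\log t}$. For large $R$ let $x=\log R$, and define
\[
\mu_R(t):=\frac5x\big(\bar V(t,R^{0.8})-\bar V(t,R^{0.6})\big)\qquad\text{for }0\le t\le R .
\]
The first lemma expresses the area through $\mu_R$.

\begin{lemma}\label{lem:area}
The function $\Sigma(t):=\Psi(t,t^{0.6})$ satisfies $\Sigma(t)\ge|K_t|$ and
\begin{gather}
\int_R^{2R}\big(\Sigma(t)-|K_t|\big)\dd t\lesssim R^{1.3},\label{eq:SigmaK}\\
\Sigma(R)=2\pi\int_{R/x^2}^R\mu_R(t)\dd t+O(R/x^2).\label{eq:Sigma}
\end{gather}
\end{lemma}

\begin{proof}
The first two claims follow from the definition of $\Psi$, \eqref{eq:tube} and $\omega_j\lesssim\sqrt j$. By \eqref{eq:Psi},
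\[
\frac{\mathrm d}{\mathrm dt}\,\frac5x\int_{R^{0.6}}^{R^{0.8}}\Psi(t,\rho)\frac{\mathrm d\rho}\rho=2\pi\mu_R(t).
\]
By \eqref{eq:shadow} and \eqref{eq:initial}, $|\mu_R|\lesssim1$. The interior gradient estimate for $V$ gives $w\lesssim\sqrt x/(1+\rho)$ in two ranges: for $t=0$ and $\rho\le R^{0.8}$, and for $t=R$ and $R^{0.6}\le\rho\le R^{0.8}$. Hence $\Psi(0,\rho)=O(R^{0.9})$ and $\Psi(R,\rho)=\Sigma(R)+O(R^{0.9})$ for $R^{0.6}\le\rho\le R^{0.8}$. Integration over $0\le t\le R$ gives \eqref{eq:Sigma}.
\end{proof}

\begin{proposition}\label{prop:taub}
We have $\mu_R(t)=(\mm+o(1))x^{-1/2}$, uniformly for $R/x^2\le t\le R$.
\end{proposition}

\begin{proof}
\textit{Step 1. Good scales.} Fix a small $\varepsilon>0$. By Lemma \ref{lem:tele}, \eqref{eq:initial} and Chebyshev's inequality, at least half of the integers $j\in[n,(1+\varepsilon)n]$ satisfy $\omega_j\le C_\varepsilon j^{-1/2}$. By Proposition \ref{prop:near}, all but $o(n)$ of them satisfy $E_j(\tilde L_j)\le\varepsilon$. Call $j$ good if it has both properties.

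For large good $j$, \eqref{eq:drag} with $L=\tilde L_j$ gives $m_j^2\log T=\mm^2+O(\varepsilon)$. To find the sign, apply \eqref{eq:profile} with $\rho=T^{0.6}$ and use Lemma \ref{lem:blow}:
\begin{equation}\label{eq:sign}
0.4\,m_j\log T\ge M(T)-\bar V(0,T^{0.6})-C\omega_j\ge-o(\sqrt{\log T}).
\end{equation}
Hence $m_j=(\mm+O(\varepsilon))/\sqrt{\log T}$.

\textit{Step 2. All scales.} Choose good indices $i$ and $n$ with
\[
R^{1-3\varepsilon}\le2^i\le R^{1-\varepsilon},\qquad R\le2^n\le R^{1+2\varepsilon}.
\]
Let $R/x^2\le t\le R$ and $R^{0.6}\le\rho\le R^{0.8}$. The function $\bar V$ decreases in $t$, and $M(2^i)\le M(2^n)$. So \eqref{eq:profile} gives
\begin{align*}
0\le\bar V(2^i,\rho)-\bar V(t,\rho)&\le\bar V(2^i,\rho)-\bar V(2^n,\rho)\\
&\le m_n\log\frac{2^n}\rho-m_i\log\frac{2^i}\rho+o(1)=O(\varepsilon\sqrt x).
\end{align*}
Using \eqref{eq:profile} at the scale $2^i$ once more, we get
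\[
\mu_R(t)=m_i+O(\varepsilon x^{-1/2})=(\mm+O(\varepsilon))x^{-1/2}.
\]
Since $\varepsilon$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
The drag is positive by Proposition \ref{prop:level}, and the bound for the width is in \eqref{eq:initial}. By \eqref{eq:Sigma} and Proposition \ref{prop:taub}, $\Sigma(t)/\mathcal S(t)\to1$. The assertions about $|K_t|$ now follow from $|K_t|\le\Sigma(t)$ and \eqref{eq:SigmaK}.
\end{proof}

\section{Convex cavities and Levinson's formula}\label{sec:convex}

Assume that $K\cap\{t\ge t_0\}$ is convex. This set is closed and unbounded, and its only asymptotic direction is $e$. Hence the sections $K_t$ increase for $t\ge t_0$. After increasing $t_0$ and translating in $y$, we may assume $0\in K_{t_0}$. By Theorem \ref{thm:general} and monotonicity, $|K_t|/\mathcal S(t)\to1$. In particular, $d(t)=\max_{K_t}|y|$ for large $t$.

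For a unit vector $\sigma\in\R^2$, the support function $H(t,\sigma)=\max_{K_t}y\cdot\sigma$ is nonnegative, nondecreasing and concave in $t$. Thus, for large $t$ and all $t'\ge t_0$,
\begin{equation}\label{eq:support}
H(t',\sigma)\le H(t,\sigma)+\frac{2d(t)}t(t'-t)_+ .
\end{equation}
It follows that $d(2t)\le3d(t)$, so $L_j$ is comparable to $d(T)$.

\subsection{Oscillation near the cavity}

Define
\begin{gather*}
\alpha_j:=\frac{d(T)^2}T,\qquad k_j:=M(T)-m_j\log\frac T{L_j},\\
Z_j:=\overline D\cap\{T\le t\le2T,\ \rho\le L_j/2\}.
\end{gather*}

\begin{lemma}\label{lem:osc}
We have $\alpha_j\lesssim\omega_j$, and $V=k_j+O(\omega_j)$ on $Z_j$.
\end{lemma}

\begin{proof}
\textit{Step 1. The cylinder $\{\rho=L_j,\ T/2\le t\le4T\}$.} At some value of $t$ in this range, $\bar w(t,L_j)\lesssim\omega_j/T$. By Harnack's inequality and $|v|^2\le2w$, the oscillation of $V$ on that circle is $O(\sqrt{\alpha_j\omega_j})$. By \eqref{eq:line} and \eqref{eq:profile},
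\[
|V-k_j|\lesssim\omega_j+\sqrt{\alpha_j\omega_j}\qquad\text{on the cylinder.}
\]

\textit{Step 2. The set $Z_j$.} Let $X=(t,y)\in Z_j$, and choose $\sigma$ with $y\cdot\sigma\ge H(t,\sigma)$. Put $\lambda=4L_j/T$ and
\[
X_\pm(s)=(t\pm s,\ y+\lambda s\sigma).
\]
Both segments first reach the cylinder at some $s_\pm\le T/2$. By \eqref{eq:support}, the point $X_\pm(s)$ has distance at least $\lambda s/2$ from $K$. This remains true when the point is moved in the direction $\sigma$ up to the cylinder. Harnack's inequality therefore gives
\[
w(X_\pm(s))\le C_\varepsilon\,\bar w(t\pm s,L_j)\qquad\text{for }\varepsilon T\le s\le s_\pm .
\]
Since $|v|^2\le2w$,
\[
\pm\frac{\mathrm d}{\mathrm ds}V(X_\pm(s))\le-w+\lambda|v|\le\min\Big\{\frac{\lambda^2}2,\ \lambda\sqrt{2w}\Big\}.
\]
Use the first bound for $s\le\varepsilon T$ and the second for $s\ge\varepsilon T$. Then both $V(X_+(s_+))-V(X)$ and $V(X)-V(X_-(s_-))$ are at most $C\varepsilon\alpha_j+C_\varepsilon\sqrt{\alpha_j\omega_j}$. With Step 1 and Young's inequality we obtain, for every $\varepsilon>0$,
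\begin{equation}\label{eq:osc}
|V-k_j|\le\varepsilon\alpha_j+C_\varepsilon\omega_j\qquad\text{on }Z_j .
\end{equation}

\textit{Step 3. The width.} Follow a streamline from an outermost point of $K_{2T}$ back to $t=T$. By \eqref{eq:chord} and \eqref{eq:osc},
\[
\frac{(d(2T)-d(T))^2}{3T}\le2\varepsilon\alpha_j+2C_\varepsilon\omega_j .
\]
For a fixed small $\varepsilon$ this implies $\alpha_{j+1}\le\frac23\alpha_j+C\omega_j$. By \eqref{eq:omega},
\[
\frac{\alpha_{j+1}}{\omega_{j+1}}\le\frac89\,\frac{\alpha_j}{\omega_j}+C .
\]
So $\alpha_j/\omega_j$ is bounded, and \eqref{eq:osc} gives the second claim.
\end{proof}

For a general cavity, the bound $\omega_j\lesssim j^{-1/2}$ is available only on average. In the convex case, a summation argument of Saint-Venant type gives it on every scale.

\begin{proposition}\label{prop:all}
We have $\omega_j\lesssim j^{-1/2}$ for all large $j$.
\end{proposition}

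\begin{proof}
Let $i<n\le1.2\,i$. The function $V$ is nondecreasing along a streamline in $\Gamma$. So Lemma \ref{lem:osc} gives $k_i-k_n\le C(\omega_i+\omega_n)$.

For $L_n\le\rho\le2^i$, formula \eqref{eq:profile} shows that $\bar V(2^i,\rho)-\bar V(2^n,\rho)$ differs by $O(\omega_i+\omega_n)$ from an affine function of $\log\rho$. The values of this function at the two endpoints are
\[
k_i-k_n+m_i\log\frac{L_n}{L_i}\qquad\text{and}\qquad M(2^i)-M(2^n)+m_n(n-i)\log2 .
\]
We have $L_n/L_i\le3^{n-i}$ and $|m_i|+|m_n|\lesssim i^{-1/2}$. Hence both values are at most $C(\omega_i+\omega_n+(n-i)i^{-1/2})$. Lemma \ref{lem:tele} now gives
\[
\sum_{l=i}^n\omega_l\lesssim\omega_i+\omega_n+(n-i)i^{-1/2}.
\]

Fix $j$ and put $s_q=\sum_{|l-j|\le q}\omega_l$. For $1\le q\le j/11$ we have shown that $s_q\le C_0(s_q-s_{q-1}+qj^{-1/2})$ with some $C_0>1$. Equivalently,
\[
s_{q-1}\le(1-1/C_0)s_q+qj^{-1/2}.
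\]
Iterating up to $q=\lfloor j/11\rfloor$, where $s_q\lesssim\sqrt j$, we get
\[
\omega_j=s_0\lesssim(1-1/C_0)^{\lfloor j/11\rfloor}\sqrt j+j^{-1/2}\lesssim j^{-1/2}.\qedhere
\]
\end{proof}

\subsection{Proof of Levinson's formula}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
\textit{Proof of \textup{(ii)}.} By Lemma \ref{lem:osc} and Proposition \ref{prop:all}, $d(t)^2\lesssim t/\sqrt{\log t}$. Since $\pi d(t)^2\ge|K_t|\sim\mathcal S(t)$, the quantities $d(t)$ and $g(t)$ are comparable. The inradius of a planar convex set is at least its area divided by its perimeter. This proves (ii).

\textit{Proof of \textup{(i)}.} We now know that
\[
\log\frac T{L_j}=\frac12\log T+\frac14\log\log T+O(1).
\]
By \eqref{eq:tube}, $E_j(L_j)\lesssim L_j^2\omega_j/T\lesssim1/j$. So \eqref{eq:drag} gives $\pi m_j^2\log(T/L_j)=\Dr+O(1/j)$, and $m_j>0$ as in \eqref{eq:sign}. Therefore
\[
m_j=m_*(T)+O(j^{-3/2}),\qquad\text{where}\quad
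m_*(t):=\frac{\mm}{\sqrt{\log t}}\Big(1-\frac{\log\log t}{4\log t}\Big).
\]
Let $R/x^2\le t\le R$, and choose $j$ with $T\le t<2T$. By \eqref{eq:profile},
\[
\mu_R(t)=m_j+O(\omega_j/x)=m_*(R)+O\big(x^{-3/2}(1+\log(R/t))\big).
\]
Then \eqref{eq:Sigma} gives $\Sigma(R)=2\pi Rm_*(R)+O(Rx^{-3/2})$.

By \eqref{eq:SigmaK}, there is $t\in[R-\sqrt R,R]$ with $\Sigma(t)-|K_t|\lesssim R^{0.8}$. Since $|K_t|\le|K_R|\le\Sigma(R)$, the same expansion holds for $|K_R|$. Thus
\[
g(R)^2=\frac{2\mm R}{\sqrt{\log R}}\Big(1-\frac{\log\log R}{4\log R}+O\Big(\frac1{\log R}\Big)\Big).
\]
Taking square roots gives \eqref{eq:Lev} with $C_*=\sqrt{2\mm}=(8\Dr/\pi)^{1/4}$.

\textit{Proof of \textup{(iii)}.} We first bound $M$ from below. Fix a small angle $\tau>0$, and let $\mathcal C$ be the set of unit vectors whose angle with $e$ is at least $\tau$. By conservation of mass, the flux of $v$ through $s\,\mathcal C$ equals $\Psi(s\cos\tau,s\sin\tau)$. Hence
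\[
\frac{\mathrm d}{\mathrm ds}\int_{\mathcal C}V(sX)\dd\mathcal H^2(X)
\ge\frac{|K_{s\cos\tau}|}{s^2}=(1+o(1))\frac{2\pi\mm\cos\tau}{s\sqrt{\log s}} .
\]
By Lemma \ref{lem:blow}, the integral over $\mathcal C$ is at most $(4\pi+o(1))M(s)$. Integrating and letting $\tau\to0$, we get $M(s)\ge(\mm-o(1))\sqrt{\log s}$. It follows that
\begin{equation}\label{eq:klower}
k_j\ge\big(\tfrac12\mm-o(1)\big)\sqrt{\log T}.
\end{equation}

Suppose that $K_t/g(t)\to K_\infty$, and that some $z$ with $|z|<1$ does not belong to $K_\infty$. Put $g_*(t)=\sqrt{2\mm}\,t^{1/2}(\log t)^{-1/4}$. For large $t$, the curve $t\mapsto(t,g_*(t)z)$ lies in $D$, and hence in the sets $Z_j$. Along this curve,
\[
\frac{\mathrm d}{\mathrm dt}V=-w+g_*'\,z\cdot v'\le\frac12|z|^2(g_*')^2\le\frac{\mm|z|^2}{4t\sqrt{\log t}} .
\]
So $V\le C+\frac12\mm|z|^2\sqrt{\log t}$ on the curve. This contradicts \eqref{eq:klower} and Lemma \ref{lem:osc}. Therefore $K_\infty$ contains the closed unit disc. Since $K_\infty$ is convex and has area $\pi$, it equals that disc.
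\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:axi}]
Here $K=\{t\ge1,\ |y|\le g(t)\}$ and $|K_t|=\pi g(t)^2$. By \cite[Lemma 2.2]{LLWX}, $g$ is concave along $\Gamma$. Hence Theorem \ref{thm:convex} applies.
\end{proof}

\end{document}
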